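\documentclass[12pt, reqno]{amsart}

\usepackage{amsmath, amsthm, amssymb}
\usepackage[margin=1.0in]{geometry}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Fpbar}{\overline{\mathbb{F}}_p}
\newcommand{\Kbar}{\overline{K}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Nm}{\mathrm{Nm}}
\newcommand{\hh}{\hat{h}}
\newcommand{\eps}{\varepsilon}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\fS}{\mathfrak{S}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
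\newcommand{\cR}{\mathcal{R}}
\newcommand{\bE}{\mathbf{E}}

\title[Newton slopes and Diophantine approximation]{Newton slopes and Diophantine approximation \\ on abelian varieties in characteristic $p$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $A$ be an abelian variety over a global function field $K$ and let $v$ be a place of $K$. Using overconvergent $F$-isocrystals, we determine the exact exponent $\theta$ for which the order of contact at $v$ between a rational point $P$ and the origin is $O(\hh(P)^{\theta})$. It is given by a formula in the Newton slopes and the endomorphism algebra of $A$, and it is less than $1$ if $A$ has no isotrivial factor. As a consequence, Faltings's approximation theorem holds for such $A$ with a power saving. We also show that Voloch's exponent $1/2$ for sufficiently general ordinary varieties fails in general, and that no exponent below $1$ works in all dimensions.
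\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

A rational point on an abelian variety cannot be very close to a subvariety without lying on it. Over number fields this is a theorem of Faltings \cite{Fal91}, which implies Lang's conjecture on integral points of affine open subsets. Over function fields of characteristic zero, see Buium--Voloch \cite{BV93} and the recent work of Gao \cite{Gao26}. In characteristic $p$ the problem is different, because inseparable endomorphisms pull points rapidly toward the origin. More precisely, let $K$ be a global function field of characteristic $p$, let $v$ be a place of $K$, and let $A/K$ be an abelian variety of dimension $g>0$. Let $\hh$ be the N\'eron--Tate height of a symmetric ample line bundle. For $P \in A(K)$, let $\lambda_v(P)$ be the supremum of the integers $N \geq 0$ such that $P$ reduces to zero modulo $\m_v^N$ in the N\'eron model. The trivial bound is $\lambda_v(P) \ll 1+\hh(P)$ for $P \neq 0$, and the problem is to find the true order of growth.

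In \cite{Vol90, Vol95}, Voloch obtained the bound $\lambda_v(P) \ll 1+\hh(P)^{1/2}$ for non-isotrivial elliptic curves, and for ordinary abelian varieties satisfying a Kodaira--Spencer condition. He deduced the analogue of Lang's conjecture for these varieties, and left the general case open. Hrushovski \cite{Hru96} reduced the approximation of an arbitrary subvariety to the approximation of the origin, when $A$ has no isotrivial factor. In this work we determine the order of growth of $\lambda_v$ for every $A$.

The answer involves the Newton slopes of $A[p^\infty]$ over $\Kbar$, which we normalize so that $\Q_p/\Z_p$ has slope $0$ and $\mu_{p^\infty}$ has slope $1$. Each primitive central idempotent $\eps$ of $\End(A_{\Kbar}) \otimes \Q_p$ cuts out a nonzero $p$-divisible group $\eps A[p^\infty]$, up to isogeny. For $s \in [0,1]$, let $\eps_s$ be the sum of those $\eps$ for which the \emph{largest} slope of $\eps A[p^\infty]$ is $s$. Let $h_s$ be the height of $\eps_s A[p^\infty]$, and put
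\begin{equation} \label{eq-theta}
\theta(A) = \frac{g}{\sum_s s\, h_s}.
\end{equation}
We call an abelian variety \emph{isotrivial} if it is isogenous over $\Kbar$ to one defined over $\Fpbar$.

\begin{theorem} \label{mainthm}
Suppose that $A(K)$ is infinite. Let $\theta$ be the maximum of $\theta(B)$ over the $K$-simple isogeny factors $B$ of $A$ for which $B(K)$ is infinite. Then
$$0 < \limsup_{\substack{P \in A(K) \\ \hh(P) \to \infty}} \frac{\lambda_v(P)}{\hh(P)^{\theta}} < \infty.$$
Moreover, for any $K$-simple $B$ we have $\tfrac12 \leq \theta(B) \leq 1$, and $\theta(B)=1$ if and only if $B$ is isotrivial.
\end{theorem}

There is no hypothesis on $p$ or on the reduction of $A$ at $v$, and the exponent does not depend on $v$. For example, if $\End(A_{\Kbar}) = \Z$ and $s$ is the largest slope, then $\theta = 1/(2s)$. In this case Voloch's exponent is correct precisely when $A$ has positive $p$-rank. Further examples are given in Section \ref{sec:examples}. Together with Hrushovski's theorem, we get a power-saving form of Faltings's theorem. Here $\lambda_{X,v}$ is a local height relative to $X$, in the sense of \cite{Sil87}.

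\begin{corollary} \label{maincor}
Suppose that $A$ has no isotrivial factor, and let $\Theta$ be the maximum of $\theta(B)$ over all $K$-simple factors $B$ of $A$. Then $\Theta \leq 2g^2/(2g^2+1)$, and for every closed subvariety $X \subset A$ we have
$$\lambda_{X,v}(P) \ll 1 + \hh(P)^{\Theta} \qquad (P \in A(K) \setminus X).$$
In particular, if $D$ is an ample effective divisor on $A$ and $S$ is a finite set of places, then every set of $S$-integral points of $A \setminus D$ is finite.
\end{corollary}

We are not aware of any published improvement of the trivial bound that covers all abelian varieties without isotrivial factors. Related results in characteristic $p$ include Scanlon's $abc$ theorem for commutative algebraic groups \cite{Sca97}, and the work of de Jong--Looper--Shokrieh \cite{dJLS26} on approximation by torsion points.

We deduce Theorem \ref{mainthm} from a finer statement, which computes $\lambda_v(P)$ up to a bounded factor from the $p$-adic position of $P$ in the Mordell--Weil group. It plays the role of an estimate for linear forms in abelian logarithms. Fix a norm $\| \cdot \|$ on the finite-dimensional $\Q_p$-vector space $A(K) \otimes \Q_p$, where $|p|_p = p^{-1}$.

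\begin{theorem} \label{thm-formula}
For every $s>0$ and every nonzero $P \in A(K)$ with $\lambda_v(P) \geq 1$, we have
\begin{equation} \label{eq-upper}
\|\eps_s P\| \ll \lambda_v(P)^{-s}.
\end{equation}
Moreover, for all nonzero $P$ in a suitable finite-index subgroup of $A(K)$,
\begin{equation} \label{eq-formula}
\lambda_v(P) \asymp \min_{s>0} \|\eps_s P\|^{-1/s}.
\end{equation}
The implied constants depend only on $A$, $K$, $v$ and the norm.
\end{theorem}

The main point is \eqref{eq-upper}. Dividing rational points by powers of $p$ gives a $p$-divisible group, and a point with $\lambda_v(P) \geq N$ gives a vector in its Dieudonn\'e module which is horizontal and Frobenius-invariant to order $N$ at $v$ (Section \ref{sec:kummer}). In Section \ref{sec:global} we show that the projection onto the extreme slope, together with its derivatives, detects every vector of the $\eps_s$-part of this module. This rests on the minimal slope theorem of Tsuzuki \cite{Tsu23} and D'Addezio \cite{DA23}. The idea of applying that theorem to Kummer extensions, one idempotent at a time, is due to Ambrosi \cite{Amb23}, who used it to study points over the perfect closure of $K$. In Section \ref{sec:local} we show that the projection of our vector has size $O(N^{-s})$. This uses de Jong's reverse slope filtration \cite{dJ98}, and is akin to the relation between slopes and logarithmic growth studied by Dwork \cite{Dwo73} and Chiarellotto--Tsuzuki \cite{CT11}. The method treats all Newton polygons in the same way. However, we use the finiteness of the constant field, and we do not make the constants explicit.

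\section{Preliminaries on abelian varieties} \label{sec:prelim}

Recall that $A(K)$ is finitely generated. We write $\End(A)$ for the ring of endomorphisms defined over $K$. By the N\'eron mapping property,
\begin{equation} \label{eq-monotone}
\lambda_v(f(P)) \geq \lambda_v(P) \quad \text{and} \quad \lambda_{v'}(P) \geq \lambda_v(P)
\end{equation}
for every homomorphism $f \colon A \rightarrow B$, and for every place $v'$ above $v$ in a finite extension of $K$.

Let $\cG$ be the formal group of the N\'eron model over the ring of integers of $K_v$. Then $\cG(\m_v)$ is an abelian pro-$p$ group of finite index in $A(K_v)$. It is an $\End(A) \otimes \Z_p$-module, and the subgroups $\cG(\m_v^N)$ are submodules. Let $n_0$ be the order of the torsion subgroup of $A(K)$, and put
$$\Lambda = n_0 \big(A(K) \cap \cG(\m_v)\big).$$
This is a torsion-free, $\End(A)$-stable subgroup of finite index in $A(K)$. Since all norms on $A(K) \otimes \Q_p$ are equivalent, we may take the one with unit ball $\Lambda \otimes \Z_p$ and values in $p^{\Z} \cup \{0\}$.

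\begin{lemma} \label{lem-eps}
Each $\eps_s$ is a central element of $\End(A) \otimes \Q_p$. If $A$ is $K$-simple, then $\theta(A) = \theta(B)$ for every simple factor $B$ of $A_{\Kbar}$.
\end{lemma}

\begin{proof}
The group $\mathrm{Aut}(\Kbar/K)$ permutes the primitive central idempotents and preserves slopes, so it fixes $\eps_s$. If $A$ is $K$-simple, this group permutes the isogeny classes of simple factors of $A_{\Kbar}$ transitively, so these factors all have the same $\theta$. The numerator and the denominator of \eqref{eq-theta} are both additive in products, which gives the second claim.
\end{proof}

Suppose that $A$ is $K$-simple, and let $F$ be the center of $\End(A) \otimes \Q$. This is a number field, say of degree $d$. Each prime $\p \mid p$ of $F$ belongs to exactly one $\eps_s$, and we write $s = s_\p$. The rational Dieudonn\'e module of $A_{\Kbar}$ is free over $F \otimes W(\Kbar)$, since endomorphisms act on it with rational characteristic polynomials. Therefore
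\begin{equation} \label{eq-weights}
\sum_{\p \mid p} s_\p [F_\p : \Q_p] = \frac{d}{2g} \sum_s s\, h_s = \frac{d}{2 \theta(A)}.
\end{equation}

\begin{proposition} \label{prop-range}
Let $A$ be $K$-simple. If $A$ is isotrivial then $\theta(A) = 1$. Otherwise,
$$\frac12 \leq \theta(A) \leq \frac{2g^2}{2g^2+1}.$$
\end{proposition}

\begin{proof}
Let $g_s$ be the dimension of $\eps_s A[p^\infty]$, which is the sum of its slopes. We have $\sum g_s = g$ and $\sum h_s = 2g$. Also $g_s \leq s h_s \leq h_s$, with equality on the left if and only if $\eps_s A[p^\infty]$ is isoclinic. The denominator of a slope is at most $2g$. Hence $\theta(A) \geq 1/2$, and either all the $\eps_s A[p^\infty]$ are isoclinic and $\theta(A)=1$, or $\sum s h_s \geq g + 1/(2g)$. It remains to show that the first case occurs if and only if $A$ is isotrivial.

If $A$ is isotrivial, then a power of the Frobenius endomorphism is central in $\End(A_{\Kbar}) \otimes \Q$. Its valuations give the slopes \cite{Tat69}, so each primitive central idempotent cuts out an isoclinic group.

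Conversely, suppose that all the $\eps_s A[p^\infty]$ are isoclinic. The same is then true for the reduction $A_x$ at all but finitely many places $x$. Let $q_x$ be the order of the residue field and let $\pi_x$ be the Frobenius endomorphism of $A_x$. A place $w$ of the \'etale algebra $F[\pi_x]$ above $\p$ cuts out a nonzero summand of $A_x[p^\infty]$ of slope $w(\pi_x)/w(q_x)$, so this ratio equals $s_\p$. Thus, if two homomorphisms $\tau, \tau' \colon F[\pi_x] \rightarrow \overline{\Q}$ agree on $F$, the quotient of Weil numbers $\tau(\pi_x)/\tau'(\pi_x)$ has absolute value $1$ at every place. It is therefore a root of unity, of degree at most $4g^2$. It follows that $\pi_x^n \in F$ for some $n \geq 1$ independent of $x$.

Let $\ell \neq p$ be a prime. By the Chebotarev density theorem, the $n$th power of every element of the image of Galois in $\mathrm{GL}(V_\ell A)$ lies in $F \otimes \Q_\ell$. The $n$th powers in an $\ell$-adic Lie group contain an open subgroup, so over a finite extension of $K$ the Galois group acts through $F \otimes \Q_\ell$. By the Tate conjecture, proved by Zarhin and Mori (see \cite{MB85}), $\End(A_{\Kbar}) \otimes \Q$ contains a commutative semisimple subalgebra of dimension $2g$. Such an abelian variety is isotrivial by a theorem of Grothendieck \cite{Oor73}.
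\end{proof}

\section{Kummer extensions and Dieudonn\'e modules} \label{sec:kummer}

By \eqref{eq-monotone}, it is enough to prove \eqref{eq-upper} after a finite extension of $K$. We may therefore make the following assumption.

\begin{assumption} \label{assump}
In Sections \ref{sec:kummer}--\ref{sec:local}, all endomorphisms of $A_{\Kbar}$ are defined over $K$, the reduction of $A$ at $v$ is semistable, and the residue field of $v$ is the constant field $k$ of $K$. We also fix $s>0$ with $\eps_s \neq 0$.
\end{assumption}

\subsection{Coefficient rings} Choose a uniformizer $t \in K$ at $v$, so that $K_v = k(\!(t)\!)$. Let $U$ be a smooth affine curve with function field $K$. We take $U$ so small that $t \colon U \rightarrow \mathbb{G}_m$ is \'etale, $A$ extends to an abelian scheme over $U$, and $\eps_s A[p^\infty]$ has constant Newton polygon on $U$. Put $W = W(k)$. We use the following rings.
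\begin{itemize}
\item Let $\fS = W[\![t]\!]$.
\item Let $\mathcal{O}_{\cE}$ be the $p$-adic completion of $\fS[1/t]$, and let $\cE = \mathcal{O}_{\cE}[1/p]$.
\item Let $\cR$ be the $p$-adically complete \'etale lift of $\mathcal{O}(U)$ over $W[t^{\pm 1}]$.
\item Let $\widetilde{\cR} = W(\mathcal{O}(U)^{\mathrm{perf}})$ and $\cB = W(K_v^{\mathrm{perf}})[1/p]$.
\end{itemize}
The rings in the first three items carry a Frobenius lift $\sigma$ with $\sigma(t) = t^p$, and the derivation $\partial = t \frac{d}{dt}$. We have $\partial \sigma = p \sigma \partial$. By \'etaleness there is an embedding $\cR \rightarrow \mathcal{O}_{\cE}$ which commutes with $\sigma$ and $\partial$. There are also compatible $\sigma$-equivariant embeddings $\cR \rightarrow \widetilde{\cR}$ and $\cE \rightarrow \cB$, which send $t$ to its Teichm\"uller lift.

Let $I = \Z[1/p] \cap [0,1)$. Since $t$ is a $p$-basis of both $\mathcal{O}(U)$ and $K_v$, every element of $\widetilde{\cR}$ (resp.~$\cB$) has a unique expansion
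\begin{equation} \label{eq-expansion}
x = \sum_{r \in I} t^r x_r,
\end{equation}
where the $x_r$ lie in $\cR$ (resp.~$\cE$) and tend to $0$ $p$-adically.

For a $p$-divisible group $G$, let $\bE(G)$ be the linear dual of its contravariant Dieudonn\'e crystal \cite{BBM82}. This functor is covariant, exact, and compatible with base change. Its value on $\cR$, $\fS$, $\fS/t^N$ or $\mathcal{O}_{\cE}$ is a finite projective module with two operators. One is the operator $\partial$ given by the connection. The other is the $\sigma$-semilinear transpose of the Verschiebung, which we denote by $p\varphi$. With this normalization, $\bE(\Q_p/\Z_p)$ is the trivial object, and a slope $a$ of $G$ gives the slope $-a$ of $\varphi$.

\subsection{Kummer extensions} For $n \geq 1$, put
\begin{equation} \label{eq-kummer}
G_\Lambda[p^n] = \{(y,P) \in A \times \Lambda \: \mid \: p^n y = P\} \big/ \{(P, p^nP) \: \mid \: P \in \Lambda\}.
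\end{equation}
These finite flat group schemes form a $p$-divisible group over $U$, and there is an $\End(A)$-equivariant exact sequence
$$0 \rightarrow A[p^\infty] \rightarrow G_\Lambda \rightarrow \Lambda \otimes \Q_p/\Z_p \rightarrow 0.$$
We apply $\bE$, evaluate on $\cR$, invert $p$, and take the image of $\eps_s$. This gives an exact sequence of convergent $F$-isocrystals on $U$,
\begin{equation} \label{eq-sequence}
0 \rightarrow M \rightarrow E \xrightarrow{\kappa} V \otimes_{\Q_p} \cR[1/p] \rightarrow 0, \qquad V = \eps_s (\Lambda \otimes \Q_p).
\end{equation}
The smallest slope of both $M$ and $E$ is $-s$.

There is a local version of this construction which extends across $v$. Since the reduction is semistable, multiplication by $p$ is finite and flat on $\cG$, so $\cG$ defines a $p$-divisible group over $k[\![t]\!]$ \cite{Tat67}. As $\Lambda \subset \cG(\m_v)$, we may replace $A$ by $\cG$ in \eqref{eq-kummer}. We get a $p$-divisible group $\cG_\Lambda$ over $k[\![t]\!]$, which is an extension of $\Lambda \otimes \Q_p/\Z_p$ by $\cG[p^\infty]$. Its generic fiber is a $p$-divisible subgroup of $(G_\Lambda)_{K_v}$. Let
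$$L = \eps_s \big( \bE(\cG_\Lambda)(\fS) \big) \subset \bE(\cG_\Lambda)(\fS)[1/p].$$
This is a finitely generated $\fS$-module, stable under $\partial$ and $p\varphi$. There is an injection
\begin{equation} \label{eq-local-global}
L \otimes_{\fS} \cE \rightarrow E \otimes_{\cR} \cE
\end{equation}
which commutes with $\partial$ and $\varphi$. In particular, $\kappa$ is defined on $L$, where it takes values in $V \otimes_{\Q_p} \fS[1/p]$.

\begin{definition} \label{def-flat}
Let $N \geq 1$. A vector $x \in L$ is \emph{$N$-flat} if $\partial x \in t^N L$ and $p(\varphi x - x) \in t^N L$.
\end{definition}

\begin{lemma} \label{lem-flat}
If $P \in \Lambda$ and $\lambda_v(P) \geq N$, then there is an $N$-flat vector $x \in L$ such that $\kappa(x) = \eps_s P \otimes 1$.
\end{lemma}

\begin{proof}
Over $k[t]/t^N$ the point $P$ vanishes, so $(0,P)$ is a point of $\cG_\Lambda[p^n]$ for every $n$. These points define a homomorphism $\Q_p/\Z_p \rightarrow \cG_\Lambda$ over $k[t]/t^N$ lifting $P \colon \Q_p/\Z_p \rightarrow \Lambda \otimes \Q_p/\Z_p$. The ideal $t^N \fS$ is stable under $\sigma$ and $\partial$. Evaluating on $\fS/t^N$, we obtain a vector $\overline{y} \in \bE(\cG_\Lambda)(\fS)/t^N$ above $P \otimes 1$, with $\partial \overline{y} = 0$ and $(p\varphi)\overline{y} = p\overline{y}$. Since $\bE(\cG_\Lambda)(\fS) \rightarrow \Lambda \otimes \fS$ is surjective, $\overline{y}$ has a lift $y$ whose image is exactly $P \otimes 1$. We take $x = \eps_s y$.
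\end{proof}

\section{Overconvergent isocrystals} \label{sec:global}

We use the following results about $F$-isocrystals on $U$.

\begin{enumerate}
\item \label{fact-ff} The functor from overconvergent to convergent $F$-isocrystals is fully faithful \cite{Ked04}. The Dieudonn\'e functor on $p$-divisible groups over $U$ is also fully faithful \cite{BM90}.
\item \label{fact-ss} The $F$-isocrystal of $A[p^\infty]$ is overconvergent. As an overconvergent $F$-isocrystal it is semisimple, and its endomorphisms are given by $\End(A) \otimes \Q_p$ \cite{dJ98, Pal22}.
\item \label{fact-oc} For $P \in A(U)$, the $F$-isocrystal of the Kummer extension of $\Q_p/\Z_p$ by $A[p^\infty]$ attached to $P$ is overconvergent \cite[\S 3]{Amb23}; see also \cite{Tri08}.
\item \label{fact-ms} Let $E_0$ be an overconvergent $F$-isocrystal with constant Newton polygon, and let $E_1 \subset E_0$ be a nonzero convergent subobject. Then the smallest overconvergent subobject of $E_0$ containing $E_1$ has the same smallest slope as $E_1$ \cite[Theorem 4.1.3]{DA23}; see also \cite{Tsu23}.
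\end{enumerate}

The group $G_\Lambda$ is the amalgamated sum, along $A[p^\infty]$, of the Kummer extensions attached to a basis of $\Lambda$. Thus, by (\ref{fact-ff}) and (\ref{fact-oc}), the sequence \eqref{eq-sequence} is an exact sequence of overconvergent $F$-isocrystals.

\begin{lemma} \label{lem-subobjects}
Every nonzero convergent sub-$F$-isocrystal of $E$ has $-s$ as a slope.
\end{lemma}

\begin{proof}
By (\ref{fact-ms}), it suffices to show that an overconvergent subobject $E_1 \subset E$ with all slopes greater than $-s$ is zero. By (\ref{fact-ss}), the isotypic components of $M$ correspond to the primitive central idempotents occurring in $\eps_s$. Each of these components has $-s$ as a slope, and hence so does every simple overconvergent subobject of $M$. Therefore $E_1 \cap M = 0$, and $\kappa$ identifies $E_1$ with a subobject of a trivial object.

If $E_1 \neq 0$, some nonzero $w \in V$ thus lifts to a morphism from the trivial object to $E$. By (\ref{fact-ff}), after multiplying by a power of $p$ we have $w \in \Lambda \otimes \Z_p$, and $w$ lifts to a homomorphism $\Q_p/\Z_p \rightarrow G_\Lambda$. The fiber of $G_\Lambda[p^n]$ over the class of $P$ in $\Lambda/p^n\Lambda$ is $[p^n]^{-1}(P)$. It follows that $w$ is divisible by $p^n$ in $A(K) \otimes \Z_p$ for every $n$. This is impossible, since $A(K)$ is finitely generated.
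\end{proof}

We next transfer this statement from $U$ to $K_v$. For a $\varphi$-module $H$ over a subring of $\cB$, let $H_{\cB}^{>}$ be the sum of the isoclinic components of $H \otimes \cB$ of slope greater than $-s$.

\begin{proposition} \label{prop-global}
No nonzero $\partial$-stable $\cE$-subspace of $E \otimes_{\cR} \cE$ is contained in $E_{\cB}^{>}$.
\end{proposition}

\begin{proof}
Let $\Pi$ be the projector of $E \otimes \cB$ onto its component of slope $-s$, with kernel $E_{\cB}^{>}$. We first check that $\Pi$ is defined over $\widetilde{\cR}[1/p]$. Since the Newton polygon is constant, $E$ has a slope filtration \cite{Kat79}. Let $E_{-s} \subset E$ be its first step, and choose an $\cR[1/p]$-linear retraction $\Pi' \colon E \rightarrow E_{-s}$. The difference $\varphi(\Pi') - \Pi'$ lies in $\Hom(E/E_{-s}, E_{-s})$, whose slopes are negative. Hence $\varphi^{-n}(\Pi')$ converges as $n \rightarrow \infty$, and its limit is $\Pi$. The ring $\widetilde{\cR}[1/p]$ is closed in $\cB$, which proves the claim.

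By \eqref{eq-expansion}, we may now write $\Pi = \sum_{r \in I} t^r \Pi_r$, where the $\Pi_r$ are $\cR[1/p]$-linear endomorphisms of $E$. Put
$$E_1 = \{x \in E \: \mid \: \Pi(\partial^j x) = 0 \text{ for all } j \geq 0\}.$$
By the uniqueness in \eqref{eq-expansion} and the Leibniz rule, $E_1$ is the common kernel of the linear maps $\partial^j(\Pi_r)$, for $j \geq 0$ and $r \in I$. It is stable under $\partial$. It is also stable under $\varphi$, because $\partial \varphi = p \varphi \partial$ and $\Pi \varphi = \varphi \Pi$. Thus $E_1$ is a convergent sub-$F$-isocrystal with all slopes greater than $-s$, and $E_1=0$ by Lemma \ref{lem-subobjects}.

The ring $\cR[1/p]$ is a Noetherian domain, so finitely many of the maps $\partial^j(\Pi_r)$ already have common kernel zero. This remains true after the flat base change to $\cE$. Applying \eqref{eq-expansion} over $\cE$, we see that a $\partial$-stable subspace of $E \otimes \cE$ killed by $\Pi$ is killed by all these maps, and is therefore zero.
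\end{proof}

\section{Estimates for flat vectors} \label{sec:local}

\subsection{Overconvergent series} By \eqref{eq-expansion}, an element of $\cB$ is a series $x = \sum_{u \in \Z[1/p]} c_u t^u$ with $c_u \in W[1/p]$. We call $x$ \emph{integral} if $v_p(x) \geq 0$. For $\rho>0$, put
$$w_\rho(x) = \inf_u \big(v_p(c_u) + \rho u \big).$$
For a vector or a matrix, we take the minimum over the entries. Let $\cB^\dagger$ be the set of $x$ such that $w_\rho(x) > -\infty$ for some $\rho>0$, and let $\cE^\dagger = \cE \cap \cB^\dagger$. Whenever the right sides are defined, we have
\begin{equation} \label{eq-w}
\begin{gathered}
w_\rho(xy) \geq w_\rho(x) + w_\rho(y), \qquad w_\rho(\sigma^{-1}x) = w_{\rho/p}(x), \\
w_{\eta\rho}(x) \geq (1-\eta) v_p(x) + \eta\, w_\rho(x) \quad (0 < \eta \leq 1).
\end{gathered}
\end{equation}
In particular, $\liminf_{\rho \to 0} w_\rho(x) \geq v_p(x)$ for $x \in \cB^\dagger$. Each set $\{w_\rho \geq c\}$ is a $p$-adically closed subgroup. We also have $w_\rho \geq 0$ on $\fS$, and $w_\rho(\partial x) \geq w_\rho(x)$ for $x \in \cE$.

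The ring $\cB^\dagger$ is a dense subfield of $\cB$. Indeed, a nonzero element has the form $p^j y(1+pz)$, where $y$ is a unit of $W[\![t^{1/p^n}]\!][1/t]$ for some $n$ and $z \in \cB^\dagger$ is integral. For small $\rho$ we have $w_\rho(pz)>0$, so the geometric series inverts $1+pz$ in $\cB^\dagger$. It follows that $\cE^\dagger$ is a field as well.

Put $H = L \otimes_{\fS} \cE^\dagger$. By \eqref{eq-local-global}, all slopes of $H$ are at least $-s$. The next lemma is a form of de Jong's reverse filtration \cite[\S 5]{dJ98}. We include the proof because we need it over the perfect closure.

\begin{lemma} \label{lem-reverse}
There exist an integer $b \geq 1$ with $bs \in \Z$, a $\cB^\dagger$-linear map $\pi \colon H \otimes \cB^\dagger \rightarrow (\cB^\dagger)^h$, and an integral $h \times h$ matrix $T$ over $\cB^\dagger$, such that $\ker(\pi \otimes \cB) = H_{\cB}^{>}$ and
\begin{equation} \label{eq-pi}
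\pi(\varphi^{-b} x) = p^{bs}\, T\, \sigma^{-b}(\pi(x)).
\end{equation}
\end{lemma}

\begin{proof}
Let $h$ be the multiplicity of the slope $-s$, and put $\Psi = p^{-bs} \varphi^{-b}$. For sufficiently divisible $b$, there is a basis of $H \otimes \cB$ adapted to the slope decomposition in which $\Psi$ has a block diagonal matrix. We may arrange that the first block, of size $h$, is integral with integral inverse, and that the inverse of the second block is divisible by $p$. We approximate this basis by a basis of $H \otimes \cB^\dagger$. In the new basis
$$\Psi = \begin{pmatrix} \alpha & \beta \\ \gamma & \delta \end{pmatrix} \circ \sigma^{-b},$$
where $\alpha^{\pm 1}$, $\beta$, $\gamma$ and $p^{-1}\delta^{-1}$ are integral matrices over $\cB^\dagger$.

For an integral matrix $Y$ of the same shape as $\beta$, write $Y' = \sigma^{-b}(Y)$. The map
$$Y \mapsto (\alpha Y' + \beta)(1 + \delta^{-1}\gamma Y')^{-1} \delta^{-1}$$
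is a $p$-adic contraction. Choose $\rho$ so small that $w_\rho \geq -1/4$ on $\alpha$, $\beta$ and $\gamma$, and $w_\rho(\delta^{-1}) \geq 1/2$. By \eqref{eq-w}, the map preserves the closed set of integral matrices with $w_\rho \geq 0$. Its fixed point $Y$ therefore has entries in $\cB^\dagger$. It is divisible by $p$ and satisfies $Y(\gamma Y' + \delta) = \alpha Y' + \beta$.

Put $\pi(x_1, x_2) = x_1 - Yx_2$ and $T = \alpha - Y\gamma$. The last equation gives $\pi \circ \Psi = T \sigma^{-b} \circ \pi$, which is \eqref{eq-pi}. Since $T$ is integral with integral inverse, $\pi$ maps $(H \otimes \cB, \Psi)$ onto an object of slope $0$ and dimension $h$. Hence its kernel is $H_{\cB}^{>}$.
\end{proof}

\subsection{Linear forms} We can now estimate any linear form on $N$-flat vectors.

\begin{proposition} \label{prop-local}
Let $f \colon H \rightarrow \cE^\dagger$ be an $\cE^\dagger$-linear form. For every sufficiently small $\rho>0$ there is a constant $C$ such that
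\begin{equation} \label{eq-good}
w_\rho(f(x)) \geq s \log_p N - C
\end{equation}
for all $N \geq 1$ and all $N$-flat $x \in L$.
\end{proposition}

\begin{proof}
Let $\mathcal{F} \subset H^\vee$ be the set of forms with this property. It is an $\cE^\dagger$-subspace by \eqref{eq-w}. Below, $C$ denotes a constant independent of $N$ and $x$, which may change from line to line.

Since $L$ is finitely generated over $\fS$, it follows from \eqref{eq-w} that for any linear map $f \colon H \rightarrow \cB^\dagger$ and any sufficiently small $\rho$,
\begin{equation} \label{eq-trivial}
w_{\rho'}(f(y)) \geq \rho' N - C \qquad (y \in t^N L, \ 0 < \rho' \leq \rho),
\end{equation}
where $C$ is also independent of $\rho'$ and $y$. If $x$ is $N$-flat then $\partial x \in t^N L$. The identity $(\partial f)(x) = \partial(f(x)) - f(\partial x)$ therefore shows that $\mathcal{F}$ is stable under $\partial$.

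We next estimate $\pi(x)$ for an $N$-flat vector $x$. Since $p\varphi$ preserves $t^N L$, we have
$$z := \varphi^b x - x = \sum_{i=0}^{b-1} \varphi^i(\varphi x - x) \in p^{-b} t^N L.$$
Apply \eqref{eq-pi} to $x = \varphi^{-b}(x+z)$ and iterate. As $s>0$ and $T$ is integral, we obtain a $p$-adically convergent series
$$\pi(x) = \sum_{j \geq 1} p^{jbs}\, T\, \sigma^{-b}(T) \cdots \sigma^{-(j-1)b}(T)\, \sigma^{-jb}(\pi(z)).$$
By \eqref{eq-w} we have $w_\rho(\sigma^{-ib}T) \geq p^{-ib} w_\rho(T)$, so $w_\rho$ of the product of matrices is bounded below independently of $j$. Put $y_j = p^{-jb}N$. By \eqref{eq-trivial} with $\rho' = p^{-jb}\rho$, the value of $w_\rho$ on the $j$th term is at least
$$jbs + \rho y_j - C = s \log_p N + (\rho y_j - s \log_p y_j) - C.$$
The function $\rho y - s\log_p y$ is bounded below for $y>0$. Thus $w_\rho(\pi(x)) \geq s \log_p N - C$.

Use \eqref{eq-expansion} to write the $i$th coordinate of $\pi|_H$ as $\sum_{r \in I} t^r \pi_{i,r}$, with $\pi_{i,r} \in H^\vee$. We have $w_\rho(\pi_{i,r}(x)) \geq w_\rho(\pi(x)) - \rho$, so every $\pi_{i,r}$ lies in $\mathcal{F}$. The annihilator of $\mathcal{F}$ is therefore a $\partial$-stable subspace of $H$ contained in $\ker(\pi \otimes \cB) = H_{\cB}^{>}$. After extending scalars to $\cE$, it is zero by \eqref{eq-local-global} and Proposition \ref{prop-global}. Hence $\mathcal{F} = H^\vee$.
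\end{proof}

\section{Proof of the main result} \label{sec:proof}

We first record the source of good approximations. Assumption \ref{assump} is not needed for this.

\begin{lemma} \label{lem-contract}
There is an integer $c \geq 0$ with the following property. For all $s \in [0,1]$ and all integers $m \geq 0$, the element $a_{s,m} = p^{c + \lceil ms \rceil} \eps_s$ lies in $\End(A) \otimes \Z_p$ and maps $\cG(\m_v)$ into $\cG(\m_v^{p^m})$.
\end{lemma}

\begin{proof}
Let $(\mathbb{D}, \mathrm{Fr})$ be the contravariant Dieudonn\'e module of $A[p^\infty]$ over $\Kbar$. The kernel $A_m$ of the $m$-fold relative Frobenius of $A$ has Dieudonn\'e module $\mathbb{D}/\mathrm{Fr}^m \mathbb{D}$. The slopes of $\eps_s \mathbb{D}[1/p]$ are at most $s$. By the Dieudonn\'e--Manin classification, the operators $p^{\lceil ms \rceil} \mathrm{Fr}^{-m}$ are therefore uniformly bounded on it. Only finitely many $\eps_s$ are nonzero, so for large $c$ every $a_{s,m}$ lies in $\End(A) \otimes \Z_p$ and kills $A_m$.

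If an endomorphism of $A$ kills $A_m$, then the power series defining its action on $\cG$ have no terms of degree less than $p^m$. Their coefficients are integral at $v$, so the endomorphism maps $\cG(\m_v)$ into $\cG(\m_v^{p^m})$. Now write $a_{s,m} = a' + p^m a''$, with $a' \in \End(A)$ and $a'' \in \End(A) \otimes \Z_p$. Both $p^m$ and $a'$ kill $A_m$, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-formula}]
To prove \eqref{eq-upper} we may make Assumption \ref{assump}. Let $N = \lambda_v(P) \geq 1$. Then $n_0P \in \Lambda$ and $\lambda_v(n_0P) \geq N$, so Lemma \ref{lem-flat} gives an $N$-flat vector $x$ with $\kappa(x) = n_0\eps_s P \otimes 1$. Choose a basis of $V$, and apply Proposition \ref{prop-local} to the coordinates of $\kappa \colon H \rightarrow V \otimes \cE^\dagger$. Their values at $x$ lie in $\Q_p$, where $w_\rho = v_p$. Thus each coordinate of $n_0 \eps_s P$ has valuation at least $s \log_p N - C$, which is \eqref{eq-upper}.

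We now return to the original field $K$. Write $\mu(P)$ for the right side of \eqref{eq-formula}. We prove \eqref{eq-formula} on $p^c \Lambda$, with $c$ as in Lemma \ref{lem-contract}. The bound $\lambda_v(P) \ll \mu(P)$ follows from \eqref{eq-upper}. For the converse, let $P = p^c Q$ with $0 \neq Q \in \Lambda$, and suppose that $\mu(Q) \geq p^m$ for an integer $m \geq 0$. For each $s>0$ we then have $\eps_s Q = p^{\lceil ms \rceil} Q_s$, where $Q_s = \eps_s Q_s \in \Lambda \otimes \Z_p$. Hence
$$P = a_{0,m} Q + \sum_{s>0} a_{s,m} Q_s$$
in $\Lambda \otimes \Z_p$. Mapping this identity to $\cG(\m_v)$, we get $\lambda_v(P) \geq p^m$ from Lemma \ref{lem-contract}. Since also $\lambda_v(P) \geq 1$, we conclude that $\lambda_v(P) \geq \mu(Q)/p \gg \mu(P)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mainthm}]
The last assertion follows from Proposition \ref{prop-range}. For the rest, suppose first that $A$ is $K$-simple, and let $F$, $d$ and $s_\p$ be as in \eqref{eq-weights}. Choose an $F$-linear isomorphism $A(K) \otimes \Q \cong F^n$. The image of $A(K)$ is commensurable with $\mathcal{O}_F^n$. Since $\hh$ is positive definite on $A(K) \otimes \mathbb{R}$, a point $P$ with coordinates $(x_i)$ satisfies
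$$\hh(P) \asymp \max_{i} \max_{\tau \colon F \rightarrow \mathbb{C}} |\tau(x_i)|^2.$$
We normalize $|\cdot|_\p$ so that it extends $|\cdot|_p$.

Let $P$ be a non-torsion point with $N = \lambda_v(P) \geq 1$, and let $x$ be a nonzero coordinate of $P$. By \eqref{eq-upper}, $|x|_\p \ll N^{-s_\p}$ whenever $s_\p>0$. The same bound is trivially true when $s_\p = 0$. By \eqref{eq-weights}, we get $|\Nm_{F/\Q}(x)|_p \ll N^{-d/(2\theta)}$. The nonzero rational number $\Nm_{F/\Q}(x)$ has bounded denominator, so its real absolute value is $\gg N^{d/(2\theta)}$. Therefore
$$\hh(P) \gg |\Nm_{F/\Q}(x)|^{2/d} \gg N^{1/\theta},$$
and the upper limit is finite.

For $m \geq 1$, let $\mathfrak{a}_m$ be the ideal of those $x \in \mathcal{O}_F$ such that $|x|_\p \leq p^{-ms_\p}$ for all $\p \mid p$. By \eqref{eq-weights}, its norm is $\asymp p^{md/(2\theta)}$. Minkowski's theorem gives a nonzero $x_m \in \mathfrak{a}_m$ with $|\tau(x_m)| \ll p^{m/(2\theta)}$ for all $\tau$. There is an integer $e \geq 1$, independent of $m$, such that $(ex_m, 0, \ldots, 0)$ is the image of a point $P_m$ in the subgroup where \eqref{eq-formula} holds. Then
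$$\lambda_v(P_m) \gg p^m \gg \hh(P_m)^{\theta}.$$
The $P_m$ are nonzero and $\lambda_v(P_m) \rightarrow \infty$, so $\hh(P_m) \rightarrow \infty$. Thus the upper limit is positive.

For general $A$, choose an isogeny $(f_i) \colon A \rightarrow \prod B_i$ with each $B_i$ simple over $K$. If $P$ is non-torsion then some $f_i(P)$ is non-torsion, and \eqref{eq-monotone} gives
$$\lambda_v(P) \leq \lambda_v(f_i(P)) \ll 1+\hh(P)^{\theta(B_i)} \ll 1+\hh(P)^{\theta}.$$
For the lower bound, choose $i$ with $B_i(K)$ infinite and $\theta(B_i) = \theta$. We take the images of the points $P_m \in B_i(K)$ under a homomorphism $B_i \rightarrow A$ with finite kernel, and apply \eqref{eq-monotone} again.
\end{proof}

\section{Subvarieties and integral points} \label{sec:subvarieties}

We use the standard properties of local heights from \cite{Sil87}. With the valuation suitably normalized, $\lambda_{\{0\},v} = \lambda_v + O(1)$ on $A(K_v) \setminus \{0\}$. The passage from the origin to an arbitrary subvariety rests on the following result.

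\begin{theorem}[Hrushovski {\cite[Theorem 6.4]{Hru96}}] \label{thm-hrushovski}
Suppose that $A$ has no isotrivial factor, and let $X \subset A$ be a closed subvariety. Then there is a finite union $Y \subset X_{\Kbar}$ of translates of abelian subvarieties such that
$$\lambda_{X,v}(P) \ll 1 + \lambda_{Y,v}(P) \qquad (P \in A(K) \setminus X).$$
\end{theorem}

Here $v$ is extended to a field of definition of $Y$, and the local heights are chosen to be nonnegative.

\begin{proof}[Proof of Corollary \ref{maincor}]
The bound on $\Theta$ follows from Proposition \ref{prop-range}. Write $Y = \bigcup_j (y_j + A_j)$ in Theorem \ref{thm-hrushovski}. Let $K'/K$ be a finite extension over which all $y_j$ and $A_j$ are defined, let $v'$ be the chosen place above $v$, and let $q_j \colon A \rightarrow A/A_j$ be the quotient map. By the functoriality of local heights,
$$\lambda_{Y,v}(P) \ll 1 + \sum_j \lambda_{v'}(q_j(P - y_j)).$$
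If $P \notin X$, then $q_j(P-y_j)$ is nonzero and has height $O(1+\hh(P))$. By Lemma \ref{lem-eps}, every $K'$-simple factor $B$ of $A/A_j$ has $\theta(B) \leq \Theta$. Theorem \ref{mainthm} over $K'$ now bounds each summand by $O(1+\hh(P)^\Theta)$; if $(A/A_j)(K')$ is finite, the summand is simply bounded.

On a set of $S$-integral points of $A \setminus D$ we have
$$h_D(P) = \sum_{v \in S} \deg(v)\, \lambda_{D,v}(P) + O(1) \ll 1 + \hh(P)^{\Theta}.$$
Since $D$ is ample and $\Theta<1$, the height is bounded on this set, so the set is finite.
\end{proof}

\section{Examples} \label{sec:examples}

Table \ref{tab:exponents} evaluates \eqref{eq-theta} for several kinds of geometrically simple $A$. Here $F$ is the center of $\End(A_{\Kbar}) \otimes \Q$. When $p$ splits in a quadratic field $F$, the slopes of the two summands of $A[p^\infty]$ are listed separately.

\begin{table}[htbp]
\centering
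\caption{Approximation exponents.}
\label{tab:exponents}
\renewcommand{\arraystretch}{1.4}
\begin{tabular}{|l|l|c|}
\hline
\textbf{Variety} & \textbf{Slopes} & $\boldsymbol{\theta(A)}$ \\ \hline
$F = \Q$, positive $p$-rank & largest slope $1$ & $1/2$ \\ \hline
$F = \Q$, $p$-rank zero & largest slope $s<1$ & $1/(2s)$ \\ \hline
$g=2$, $F$ real quadratic & $(0,1)$ and $(\frac12, \frac12)$ & $2/3$ \\ \hline
$g=3$, $F$ imaginary quadratic & $(0, \frac12, \frac12)$ and $(\frac12, \frac12, 1)$ & $2/3$ \\ \hline
Ordinary & $0$ and $1$ & $g/(2g - h_0)$ \\ \hline
Isotrivial & arbitrary & $1$ \\ \hline
\end{tabular}
\end{table}

In particular, a geometrically simple ordinary variety has exponent $1/2$ if and only if no nonzero central idempotent cuts out an \'etale $p$-divisible group. Finally, we show that the power saving in Corollary \ref{maincor} must depend on the dimension.

\begin{proposition}
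For every prime $p$ and every odd $g \geq 3$, there is a geometrically simple abelian variety $A$ of dimension $g$ over a global function field $K$ of characteristic $p$ such that $A(K)$ is infinite and
$$\frac{g}{g+1} \leq \theta(A) < 1.$$
\end{proposition}

\begin{proof}
Write $g = 2m+1$, and let $\xi$ be the Newton polygon with slopes $m/g$ and $(m+1)/g$, each of multiplicity $g$. It is not a sum of two nonzero symmetric Newton polygons, so every abelian variety with this polygon is geometrically simple.

Let $F$ be an imaginary quadratic field in which $p = \p\overline{\p}$ splits. A generator of a principal power of $\p^m \overline{\p}^{m+1}$ is a Weil number. By Honda--Tate theory \cite{Tat69}, it gives an abelian variety over $\Fpbar$ with polygon $\xi$, whose endomorphism algebra has center $F$. After an isogeny we may assume it is principally polarized. Two different choices of $F$ give two non-isogenous points of the Newton stratum of $\xi$ in the Siegel moduli space over $\Fpbar$.

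Since $\xi$ is not supersingular, this stratum is irreducible \cite{CO11}. We choose an irreducible curve in it through both points. After passing to a finite cover, the curve carries an abelian scheme, which descends to a finite constant field. Let $A/K$ be its generic fiber. It is not isotrivial, because it has two non-isogenous fibers, so $\theta(A)<1$ by Proposition \ref{prop-range}. All slopes are at most $(g+1)/(2g)$, so $\theta(A) \geq g/(g+1)$. After a finite extension of $K$, the group $A(K)$ is infinite.
\end{proof}

\end{document}
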